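\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\round}{g_{\mathrm{round}}}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem*{thm*}{\sc Theorem}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{defn}[thm]{\sc Definition}
\newtheorem{rem}[thm]{\sc Remark}

\title{A systolic inequality for geodesic flows\\ on pinched spheres of every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $g$ be a Riemannian metric on $S^n$, $n\geq 2$, with $0.83$-pinched sectional curvature. We prove the sharp inequalities
\[
\left(\frac{\ell_{\min}(g)}{2\pi}\right)^n \leq \frac{\Vol(S^n,g)}{\Vol(S^n,\round)} \leq \left(\frac{\ell_{\max}(g)}{2\pi}\right)^n,
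\]
where $\ell_{\min}(g)$ is the least length of a closed geodesic and $\ell_{\max}(g)$ is the greatest length of a short one. Equality on either side characterises Zoll metrics. The pinching constant does not depend on $n$. For $n=2$ this recovers a theorem of Abbondandolo, Bramham, Hryniewicz and Salom\~ao, while for $n\geq 3$ such inequalities were known in non-explicit $C^2$-neighbourhoods of Zoll metrics. The proof replaces Birkhoff's surface of section by a circle action on the unit tangent bundle, which is built from a Cartan connection.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{\numberline{}Introduction}

Croke showed in \cite{cro88} that a Riemannian two-sphere of given area always carries a closed geodesic of controlled length. For a metric $g$ on $S^n$, write $\ell_{\min}(g)$ for the least length of a non-constant closed geodesic, and call
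\[
\rho_{\mathrm{sys}}(g) := \frac{\ell_{\min}(g)^n}{\Vol(S^n,g)}
\]
its {\em systolic ratio}. Croke's theorem says that $\rho_{\mathrm{sys}}$ is bounded when $n=2$. The metric $\round$ of curvature one is not a maximiser. Its ratio is $\pi$, and positively curved metrics approximating the double of a flat equilateral triangle have ratio close to $2\sqrt 3$. One is therefore led to ask within which class of metrics the round sphere is optimal.

Babenko and Balacheff conjectured that the round two-sphere is a local maximiser (see \cite{bal06}). This was proved by Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{abhs17} in a non-perturbative form. If the ratio between the minimum and the maximum of the Gaussian curvature exceeds $(4+\sqrt 7)/8=0.8307\dots$, then $\rho_{\mathrm{sys}}(g)\leq \pi$. Equality holds precisely when $g$ is {\em Zoll}, which means that all its geodesics are closed and have the same minimal length. The same paper bounds the area from above in terms of the longest simple closed geodesic. Its method rests on Birkhoff's annulus of section and is confined to surfaces.

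In higher dimensions the known results around the round metric are perturbative. \'Alvarez Paiva and Balacheff \cite{apb14} studied one-parameter deformations of Zoll contact forms. Abbondandolo and Benedetti \cite{ab23} proved that Zoll contact forms, and hence Zoll metrics, are $C^3$-local maximisers in every dimension, answering the local version of a question of Berger \cite{ber70}. The three-dimensional contact case goes back to \cite{abhs18,bk21}. Abbondandolo, Benedetti and Edtmair \cite{abe25} then replaced $C^3$ by $C^2$. The neighbourhoods in these theorems are not explicit and depend on the dimension. Moreover, bounds on the sectional curvature do not control a metric in $C^2$, so these results do not directly provide a pinching constant for any $n\geq 3$.

In this paper we show that the theorem of \cite{abhs17} holds in every dimension, with no loss in the constant. Let $K$ denote the sectional curvature of $g$, seen as a function on the set of all tangent two-planes. The metric is called {\em $\delta$-pinched} when $0<\delta \max K\leq \min K$. We say that a non-constant closed geodesic is {\em short} if its length is at most $3\pi/\sqrt{\max K}$, and we let $\ell_{\max}(g)$ be the greatest length of a short closed geodesic.

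\begin{thm*}
Let $n\geq 2$ and let $g$ be a smooth $\delta$-pinched Riemannian metric on $S^n$, where
\[
\delta \geq \frac{29}{35} = 0.8285\dots
\]
Then $g$ has short closed geodesics, and
\[
\left(\frac{\ell_{\min}(g)}{2\pi}\right)^n \leq \frac{\Vol(S^n,g)}{\Vol(S^n,\round)} \leq \left(\frac{\ell_{\max}(g)}{2\pi}\right)^n.
\]
Equality holds on the left if and only if $g$ is Zoll, and the same is true on the right.
\end{thm*}

The left-hand inequality reads $\rho_{\mathrm{sys}}(g)\leq \rho_{\mathrm{sys}}(\round)$. Classical comparison geometry gives this only up to the factor $\delta^{-n/2}$, by combining the injectivity radius and volume estimates with the existence of a closed geodesic of length at most $2\pi/\sqrt{\min K}$ (see \cite{btz83}). This factor grows exponentially with the dimension. The equality case is not rigid in the Riemannian sense, because every $S^n$ has non-round Zoll metrics arbitrarily close to $\round$ (see \cite[Chapter 4]{bes78}).

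Under our assumption short closed geodesics are simple, by Klingenberg's injectivity radius estimate. When $n=2$ every simple closed geodesic is short, since its length is at most $2\pi/\sqrt{\min K}$ (see \cite[Appendix A]{abhs17}). In that case $\ell_{\max}(g)$ is the quantity considered in \cite{abhs17}, and our theorem contains the main result of that paper. We do not determine the optimal pinching constant. In particular we do not reach the value $1/4$, which is suggested for surfaces in \cite{hs18}.

\medskip

Here is an outline of the argument. Rescale $g$ so that $|K-1|\leq 3/32$. The geodesic flow is the Reeb flow of a contact form $\alpha$ on the unit tangent bundle $Y$, and its orbits close up only approximately at time $2\pi$. We close them exactly by adding a forcing term. On the bundle of orthonormal frames this term is a single matrix $\xi\in \mathfrak{so}(n+1)$, which is constant in a rotating frame. It is found by continuation, starting from circles of radius zero and ending with great circles.

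The forced orbits define a free circle action on $Y$ with Euler number $2$. If $V$ is its generator, the function $S=\alpha(V)$ is constant along the orbits. The failure of an orbit to be a geodesic is measured by a component $a$ of $\xi$. This component turns out to be the symplectic gradient of $S$, and a Lipschitz bound for it gives
\[
|a|^2 \leq \tfrac{26}{25}\, (S-\min S).
\]

Averaging $\alpha/S$ over the action produces a Zoll contact form $\theta$. We join $(\min S)\,\theta$ to $\alpha$ by a straight segment of one-forms. The derivative of the volume along this segment is the integral, against a positive measure, of $S-\min S$ plus an error which is quadratic in $a$. By the above inequality the error is dominated {\em pointwise}, so the volume does not decrease. Replacing $\min S$ by $\max S$ gives the upper bound. The constants are independent of $n$ because we use only operator norms and never compare two volume densities. No derivative of the curvature enters the estimates.

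Several ingredients have precedents. Reducing the search for closed orbits to an invariant function such as $S$ is the method of Moser \cite{mos76} and Bottkol \cite{bot80}, and it underlies the normal form of \cite{ab23}. The idea of absorbing an error which vanishes to second order on the critical set of $S$ is present in the quasi-invariant contact forms of \cite{abe25}. Viewing a pinched metric as a connection with small curvature is due to Ruh \cite{ruh71} (see also \cite{mr79}). Our computation of the Euler number follows Weinstein \cite{wei74} and Yang \cite{yan80}. The new points are the construction of the circle action from curvature bounds alone and the dimension-free volume comparison.

\section{A class of circle actions on contact manifolds}
\label{sec1}

We set $\T:=\R/2\pi\Z$. For a function $u$ on $\T$ with values in a normed space, $\bar u$ denotes the mean value and $\|u\|_2$ the $L^2$-norm with respect to the probability measure $dt/2\pi$. A prime on such a function denotes the derivative in $t$. On $\C^{n-1}$ we use the Euclidean norm and the symplectic form
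\[
\sigma(z_1,z_2) := \langle \mathrm{Re}\, z_1,\mathrm{Im}\, z_2\rangle - \langle \mathrm{Im}\, z_1,\mathrm{Re}\, z_2\rangle,
\]
so that $|\sigma(z_1,z_2)|\leq |z_1||z_2|$ and $\sigma(z,iz)=|z|^2$.

In this part, $\alpha$ is a contact form on a closed connected manifold $Y$ of dimension $2n-1\geq 3$. We orient $Y$ by $\alpha\wedge d\alpha^{n-1}$, and for any one-form $\beta$ we write
\[
\vol(\beta) := \int_Y \beta\wedge d\beta^{n-1}.
\]
We are also given a smooth free action $\psi$ of $\T$ on $Y$, with generator $V$, such that the function
\[
S:=\alpha(V)
\]
is positive and constant along the orbits. The action need not preserve $\alpha$ or its kernel.

\subsection{The connection form and adapted actions}

The one-form
\[
\theta := \frac{1}{2\pi S}\int_0^{2\pi} \psi_t^*\alpha\, dt
\]
is invariant and satisfies $\theta(V)=1$, hence $\imath_V d\theta=0$. It is a connection form on the circle bundle $Y\rightarrow B:=Y/\T$, and we denote its kernel by $H$. If $e\in H^2(B;\Z)$ is the Euler class, we call
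\[
N:=|\langle e^{n-1},[B]\rangle|
\]
the {\em Euler number} of the action. Integration along the fibres gives
\begin{equation}\label{voltheta}
|\vol(\theta)| = (2\pi)^n N.
\end{equation}

\begin{defn}\label{model}
A model of the action at $v\in Y$ consists of a vector $a\in \C^{n-1}$ and a linear map
\[
H_v \rightarrow C^\infty(\T,\C^{n-1}), \qquad w\mapsto z_w,
\]
such that $w\mapsto \bar z_w$ is an isomorphism onto $\C^{n-1}$ and
\begin{equation}\label{modeleq}
(\psi_t^*d\alpha)(w_1,w_2) = \sigma(z_{w_1}(t),z_{w_2}(t)), \qquad (\psi_t^*d\alpha)(V,w)=\sigma(a,z_w(t))
\end{equation}
for all $t\in \T$ and $w,w_1,w_2\in H_v$. We write $\zeta_w:=z_w-\bar z_w$.
\end{defn}

\begin{lem}\label{gradient}
Consider a model at $v$ and let $w\in H_v$. The function $\tau_w(t):=(\psi_t^*\alpha)(w)$ has zero mean, and
\[
dS(w) = -\sigma(a,\bar z_w), \qquad \tau_w' = \sigma(a,\zeta_w).
\]
\end{lem}

\begin{proof}
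The mean of $\tau_w$ is $S\,\theta(w)=0$. Cartan's formula $L_V\alpha=\imath_Vd\alpha+dS$ and the invariance of $S$ give $\tau_w'=\sigma(a,z_w)+dS(w)$. The left-hand side has zero mean, and both identities follow.
\end{proof}

\begin{defn}\label{adapted}
The action $\psi$ is adapted to $\alpha$ if at every $v\in Y$ it has a model such that:
\begin{enumerate}[(i)]
\item $\|z_w'\|_2\leq \frac14 |\bar z_w|$ for every $w\in H_v$;
\item $|a|^2\leq \frac{26}{25}\, \Delta(v)$, where $\Delta:=\min\{S-\min S,\ \max S-S\}$.
\end{enumerate}
\end{defn}

\begin{lem}\label{fluct}
If a model satisfies (i), then for every $w\in H_v$
\[
\|\zeta_w\|_2\leq \tfrac14 |\bar z_w|, \qquad |\zeta_w(0)|\leq \tfrac12 |\bar z_w|, \qquad |\alpha(w)|\leq \tfrac38\, |a|\, |\bar z_w|.
\]
\end{lem}

\begin{proof}
The first bound is Wirtinger's inequality. Let $G$ be the zero-mean primitive operator of Lemma \ref{green}. Then $\zeta_w=Gz_w'$, and $\tau_w=\sigma(a,G^2z_w')$ by Lemma \ref{gradient}. Since $\alpha(w)=\tau_w(0)$, the other two bounds follow from (\ref{green2}) and from
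\[
\frac{\pi}{4\sqrt 3}<\frac12, \qquad \frac{\pi^2}{4\sqrt{45}}<\frac38. \qedhere
\]
\end{proof}

\subsection{A segment of one-forms}

Given a number $T>0$, consider the one-forms
\[
\alpha_s := (1-s)\,T\theta + s\,\alpha, \qquad s\in[0,1].
\]

\begin{prop}\label{kernel}
Assume that $\psi$ is adapted to $\alpha$. For every $s\in [0,1]$ the form $d\alpha_s$ is non-degenerate on $H$. Its kernel is spanned by a vector field $V+w_s$, where $w_s$ is a section of $H$ satisfying
\[
|\alpha(w_s)|\leq \tfrac{9}{10}\,\Delta.
\]
\end{prop}

\begin{proof}
We work at a point $v$, with a model as in Definition \ref{adapted}. On $H$ the form $d\theta$ equals the average of $\psi_t^*d\alpha$ divided by $S$. Set
\[
c:=(1-s)\frac{T}{S(v)}+s, \qquad u:=\frac sc\in[0,1].
\]
By (\ref{modeleq}), for $w,w_1\in H_v$ we have
\[
d\alpha_s(w,w_1)=c\, b(w,w_1), \qquad d\alpha_s(V,w_1)=c\,u\,\sigma(a,z_{w_1}(0)),
\]
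where
\[
b(w,w_1):=(1-u)\,\overline{\sigma(z_w,z_{w_1})}+u\,\sigma(z_w(0),z_{w_1}(0)).
\]
Put $\hat z_w:=\bar z_w+u\,\zeta_w(0)$. By Lemma \ref{fluct},
\begin{equation}\label{hat}
|\hat z_w|\geq \left(1-\tfrac u2\right)|\bar z_w|,
\end{equation}
so $w\mapsto \hat z_w$ is an isomorphism. Expanding $b$ we find
\[
b(w,w_1)=\sigma(\hat z_w,\hat z_{w_1})+u(1-u)\,\sigma(\zeta_w(0),\zeta_{w_1}(0))+(1-u)\,\overline{\sigma(\zeta_w,\zeta_{w_1})}.
\]
Given $w$, choose $w_1$ such that $\hat z_{w_1}=i\hat z_w$, and set $x:=|\hat z_w|/(1-u/2)$. By (\ref{hat}), both $|\bar z_w|$ and $|\bar z_{w_1}|$ are at most $x$. Lemma \ref{fluct} then gives
\begin{equation}\label{coercive}
b(w,w_1)\geq D(u)\,x^2,
\end{equation}
where
\[
D(u):=\left(1-\frac u2\right)^2-\frac{u(1-u)}{4}-\frac{1-u}{16}=\frac{15-19u+8u^2}{16}>0.
\]
Therefore $b$ is non-degenerate.

Let $w=w_s(v)$ be the unique vector in $H_v$ with $d\alpha_s(V+w,\cdot)=0$ on $H_v$. The form $d\alpha_s(V+w,\cdot)$ also vanishes on $V+w$, so it is zero. With $w_1$ and $x$ as above,
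\[
|z_{w_1}(0)|=|\hat z_{w_1}+(1-u)\zeta_{w_1}(0)|\leq \left(1-\frac u2\right)x+\frac{1-u}{2}\,x=\left(\frac32-u\right)x.
\]
Since $b(w,w_1)=-u\,\sigma(a,z_{w_1}(0))$, inequality (\ref{coercive}) yields
\[
|\bar z_w|\leq x\leq \frac{u(3/2-u)}{D(u)}\,|a|\leq \frac94\,|a|.
\]
The last step is equivalent to $135-267u+136u^2\geq 0$, which holds because the discriminant is negative. By Lemma \ref{fluct} and condition (ii),
\[
|\alpha(w)|\leq \frac38\cdot\frac94\cdot\frac{26}{25}\,\Delta(v)\leq \frac{9}{10}\,\Delta(v). \qedhere
\]
\end{proof}

\subsection{The volume and the extremal periods}

The following volume comparison is the result of this part which we shall apply to geodesic flows.

\begin{thm}\label{abstract}
Assume that $\psi$ is adapted to $\alpha$ and has Euler number $N$. Then $2\pi\min S$ and $2\pi\max S$ are minimal periods of closed Reeb orbits of $\alpha$, and
\[
N\,(2\pi \min S)^n\leq \vol(\alpha)\leq N\,(2\pi\max S)^n.
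\]
If $S$ is not constant, both inequalities are strict. If $S$ is constant, all Reeb orbits are closed with minimal period $2\pi S$.
\end{thm}

\begin{proof}
At a point where $S$ is minimal or maximal we have $\Delta=0$, hence $a=0$. By (\ref{modeleq}), $\imath_Vd\alpha$ vanishes along the orbit of this point, so $V/S$ is the Reeb vector field there. Since the action is free, we obtain a closed Reeb orbit of minimal period $2\pi S$. If $S$ is constant, this applies to every point.

By Proposition \ref{kernel}, $\mu_s:=\theta\wedge d\alpha_s^{n-1}$ is a nowhere vanishing top-degree form. Since $\theta(V+w_s)=1$, every one-form $\beta$ satisfies
\begin{equation}\label{wedge}
\beta\wedge d\alpha_s^{n-1}=\beta(V+w_s)\,\mu_s.
\end{equation}
The function $\alpha(V+w_1)=S+\alpha(w_1)$ is positive, because $\Delta<S$. Hence $\mu_1$ is positively oriented, and by continuity so is every $\mu_s$. In particular $\vol(\theta)>0$, and (\ref{voltheta}) gives
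\[
\vol(\alpha_0)=N(2\pi T)^n.
\]
By Stokes' theorem and (\ref{wedge}),
\[
\frac{d}{ds}\vol(\alpha_s)=n\int_Y(\alpha-T\theta)\wedge d\alpha_s^{n-1}=n\int_Y\bigl(S-T+\alpha(w_s)\bigr)\,\mu_s.
\]
If $T=\min S$, the function in the last integral is at least $(S-T)/10$. If $T=\max S$, it is at most $-(T-S)/10$. Integrating over $s\in[0,1]$ gives the two inequalities, which are strict unless $S$ is constant.
\end{proof}

\begin{rem}
{\rm The proof shows that each $\alpha_s$ is a contact form, whose Reeb vector field $R_s$ is a positive multiple of $V+w_s$. Gray's theorem gives an isotopy $\varphi_s$ with $\varphi_s^*\alpha_s=f_s\alpha_0$ and $\partial_s\log f_s=(\partial_s\alpha_s)(R_s)\circ\varphi_s$. Thus, up to diffeomorphisms, $\alpha$ is pointwise at least a Zoll contact form of period $2\pi\min S$ and pointwise at most a Zoll contact form of period $2\pi\max S$.}
\end{rem}

\section{The geodesic flow on a pinched sphere}

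From now on $g$ is a $29/35$-pinched metric on $M=S^n$. The main theorem is invariant under rescaling, so we assume that $\max K=35/32$. Then
\[
|K-1|\leq \frac{3}{32}.
\]
Klingenberg's theorem says that a closed simply connected $\delta$-pinched manifold with $\delta>1/4$ has injectivity radius at least $\pi/\sqrt{\max K}$ (see \cite{kli61} and \cite[Chapter 5]{ce75}). In our case
\begin{equation}\label{inj}
\mathrm{inj}(g)\geq \frac{\pi}{\sqrt{\max K}}>3.
\end{equation}
We denote by $Y$ the unit tangent bundle and by $\alpha$ the Hilbert contact form on it, whose Reeb flow is the geodesic flow.

\subsection{The Cartan connection and the forced geodesic equation}

Let $e_0,\dots,e_n$ be the standard basis of $\R^{n+1}$. We identify $\R^n$ with the span of $e_1,\dots,e_n$ and $\R^{n-1}$ with the span of $e_2,\dots,e_n$. The Lie algebra $\g:=\mathfrak{so}(n+1)$ is endowed with the operator norm $\|\cdot\|$.

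Let $P$ be the bundle of positive orthonormal frames $x:\R^n\rightarrow T_qM$. It is compact and connected, and the map $x\mapsto xe_1$ identifies $Y$ with $P/SO(n-1)$. The {\em Cartan connection} is the $\g$-valued one-form $\omega$ on $P$ such that $\omega e_0$ is the solder form and the $\mathfrak{so}(n)$-block of $\omega$ is the Levi-Civita connection form. It maps each tangent space of $P$ isomorphically onto $\g$. The structure equations read
\begin{equation}\label{structure}
d\omega(X_1,X_2)+[\omega(X_1),\omega(X_2)]=\rho\bigl(\omega(X_1)e_0,\omega(X_2)e_0\bigr).
\end{equation}
Here $\rho(\cdot,\cdot)\in\mathfrak{so}(n)\subset \g$ is the difference between the curvature tensor of $g$ and the tensor of constant curvature one, written in the frame $x$. By Lemma \ref{karcher}, for $u_1,u_2\in\R^n$,
\begin{equation}\label{rho}
\|\rho(u_1,u_2)\|\leq \tfrac18\,|u_1||u_2|, \qquad |\rho(e_1,u_2)e_1|\leq \tfrac{3}{32}\,|u_2|.
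\end{equation}

Define $E,C\in\g$ by
\[
Ee_0=e_1,\quad Ee_1=-e_0, \qquad Ce_2=e_0,\quad Ce_0=-e_2,
\]
all other basis vectors being mapped to zero. The solutions of $\omega(x')=E$ are the parallel frames along unit speed geodesics with velocity $xe_1$. For $s\in\R$ set
\[
U_s(t):=e^{tE}e^{(\pi/2-s)C}, \qquad E_s:=U_s(t)^{-1}E\,U_s(t).
\]
The matrix $E_s$ does not depend on $t$. It generates the rotation of the plane spanned by $\sin s\, e_0+\cos s\, e_2$ and $e_1$. In particular
\[
E_0\in\mathfrak{so}(n), \qquad E_{\pi/2}=E, \qquad |E_se_0|=|\sin s|.
\]
On the round sphere, the solutions of $\omega(x')=E_s$ are frames along circles of radius $s$. We shall study the {\em forced equation}
\begin{equation}\label{forced}
\omega(x'(t))=A(t):=U_s(t)^{-1}(E+\xi)\,U_s(t),
\end{equation}
which depends on the parameters $s\in\R$ and $\xi\in\g$.

\begin{lem}\label{linearised}
Consider a smooth one-parameter family of solutions $(s,\xi,x(\cdot))$ of (\ref{forced}), and denote by a dot the derivative with respect to the parameter. Set
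\[
\eta:=\omega(\dot x), \qquad \chi:=U_s(\eta+\dot sC)U_s^{-1}.
\]
Then
\begin{equation}\label{lin}
\chi'+[\xi,\chi]=\dot\xi+f, \qquad \mbox{where} \quad f:=U_s\,\rho(Ae_0,\eta e_0)\,U_s^{-1},
\end{equation}
and
\begin{equation}\label{fbound}
\|f(t)\|\leq p\,\bigl(\|\chi(t)\|+|\dot s|\bigr), \qquad \mbox{where} \quad p:=\frac{|\sin s|+\|\xi\|}{8}.
\end{equation}
\end{lem}

\begin{proof}
By (\ref{structure}) we have $\eta'-\dot A+[A,\eta]=\rho(Ae_0,\eta e_0)$. Since $\dot A=U_s^{-1}\dot\xi U_s+\dot s[C,A]$, this can be written as
\[
(\eta+\dot sC)'+[A,\eta+\dot sC]=U_s^{-1}\dot\xi\, U_s+\rho(Ae_0,\eta e_0).
\]
Conjugating by $U_s$ and using $U_s'=EU_s$, we obtain (\ref{lin}). The bound (\ref{fbound}) follows from (\ref{rho}), because $|Ae_0|\leq|\sin s|+\|\xi\|$ and $|\eta e_0|\leq\|\chi\|+|\dot s|$.
\end{proof}

If $\chi(0)=\chi(2\pi)$, equation (\ref{lin}) splits into its mean and its oscillating part. With $\zeta:=\chi-\bar\chi$, these are
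\begin{equation}\label{split}
\dot\xi=[\xi,\bar\chi]-\bar f, \qquad \zeta'+[\xi,\zeta]=f-\bar f.
\end{equation}
Assume in addition that $\|\xi\|\leq 1/5$. The map $[\xi,\cdot]$ has norm at most $2\|\xi\|$, so Lemma \ref{green} and (\ref{fbound}) give
\begin{equation}\label{osc}
\|\chi-\bar\chi\|_\infty\leq q\,\bigl(\|\chi\|_\infty+|\dot s|\bigr), \qquad \mbox{where} \quad q:=\frac{\pi}{2}\cdot\frac{p}{1-2\|\xi\|}\leq\frac\pi8<\frac12.
\end{equation}

\subsection{Construction of the circle action}

\begin{prop}\label{action}
There is a smooth map $\xi:P\rightarrow\g$, with $\|\xi\|<1/5$ everywhere, such that the vector field $V$ defined by $\omega(V)=E+\xi$ has the following properties:
\begin{enumerate}[(i)]
\item Its flow $\psi_t$ is $2\pi$-periodic and commutes with the action of $SO(n-1)$.
\item $\xi(\psi_t(x))=e^{-tE}\xi(x)e^{tE}$ for all $t$ and $x$. Thus the orbit of $x$ solves (\ref{forced}) with $s=\pi/2$ and forcing term $\xi(x)$.
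\item For $w\in T_xP$ set
\begin{equation}\label{chiw}
\chi_w(t):=e^{tE}\,\omega(d\psi_t\,w)\,e^{-tE}.
\end{equation}
Then $w\mapsto\bar\chi_w$ is an isomorphism from $T_xP$ onto $\g$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z$ be the set of triples $(s,x,\xi)\in\R\times P\times\g$ such that $\|\xi\|<1/5$ and the solution of (\ref{forced}) starting at $x$ returns to $x$ at time $2\pi$. This solution is then $2\pi$-periodic.

We first check that $Z$ is a manifold. At a point of $Z$, consider a variation of $\xi$ alone for which the end-point at time $2\pi$ is stationary. Then $\dot s=0$ and $\chi(0)=\chi(2\pi)=0$. By (\ref{osc}),
\[
\|\chi\|_\infty\leq \|\chi-\bar\chi\|_\infty+\|\chi(0)-\bar\chi\|\leq 2q\,\|\chi\|_\infty.
\]
Hence $\chi=0$, and then $\dot\xi=0$ by (\ref{lin}). Since $\dim \g=\dim P$, the differential of the end-point with respect to $\xi$ is invertible. By the implicit function theorem, $Z$ is a smooth manifold and its projection to $\R\times P$ is a local diffeomorphism.

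A tangent vector to $Z$ has a periodic $\chi$. If $\dot s=0$ and $\bar\chi=0$, then (\ref{osc}) forces $\chi=0$ and the vector vanishes. By counting dimensions,
\begin{equation}\label{frameZ}
\mbox{the pair $(\dot s,\bar\chi)$ maps each tangent space of $Z$ isomorphically onto $\R\times\g$.}
\end{equation}
Let $W$ be the smooth vector field on $Z$ with $\dot s=1$ and $\bar\chi=0$. For this vector field (\ref{osc}) gives $\|\chi\|_\infty+1\leq 1/(1-q)$. By (\ref{split}) and (\ref{fbound}),
\begin{equation}\label{ode}
\|\dot\xi\|=\|\bar f\|\leq\frac{p}{1-q}=:F(s,\|\xi\|).
\end{equation}

Since $E_0$ generates a $2\pi$-periodic rotation of the frames, $Z$ contains $\{0\}\times P\times\{0\}$. We claim that along the flow lines of $W$ issuing from this set
\begin{equation}\label{apriori}
\|\xi\|\leq R(s):=0.08\,s^2, \qquad \forall s\in[0,\pi/2].
\end{equation}
Notice that $R(\pi/2)<1/5$ and that $F$ is smooth on $[0,\pi/2]\times[0,1/5]$. By (\ref{ode}) and the comparison principle for ordinary differential equations, it suffices to show that $F(s,R(s))\leq 0.16\,s$. For $s>0$ this is equivalent to
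\begin{equation}\label{numeric}
\left(\frac{\sin s}{s}+0.08\,s\right)\left(1+0.16\,s\left(\frac\pi2-s\right)\right)\leq 1.28\,(1-0.16\,s^2).
\end{equation}
On $(0,\pi/2]$ we have $(\sin s)/s\leq 1-s^2/6+s^4/120\leq 1-0.146\,s^2$. The first factor in (\ref{numeric}) is therefore at most $1+0.08\,s-0.146\,s^2$, which is at most $1.011$. So the left-hand side is bounded by
\[
1+0.08\,s-0.146\,s^2+0.162\,s\left(\frac\pi2-s\right)\leq 1+0.3345\,s-0.308\,s^2.
\]
The right-hand side of (\ref{numeric}) exceeds the last expression by
\[
0.28-0.3345\,s+0.1032\,s^2,
\]
which is positive because its discriminant is negative. This proves (\ref{apriori}).

By (\ref{apriori}) these flow lines stay in a compact subset of $Z$, so they reach $s=\pi/2$. Their end-points form a compact connected submanifold $\Sigma$ of $Z\cap\{s=\pi/2\}$ of full dimension, hence a connected component. The projection $\Sigma\rightarrow P$ is a covering map. Its composition with the diffeomorphism $P\rightarrow\Sigma$ given by the flow of $W$ is homotopic to the identity, so the covering has one sheet. Thus $\Sigma$ is the graph of a smooth map $\xi:P\rightarrow\g$.

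The connected group $\T\times SO(n-1)$ acts on $Z\cap\{s=\pi/2\}$ by the commuting transformations
\[
(x(0),\xi)\mapsto\bigl(x(t),e^{-tE}\xi e^{tE}\bigr), \qquad (x,\xi)\mapsto(xh,h^{-1}\xi h).
\]
Here $x(\cdot)$ is the solution of (\ref{forced}), and we use that $h\in SO(n-1)$ commutes with $E$. This action preserves the component $\Sigma$, which proves (i) and (ii). Statement (iii) is (\ref{frameZ}) for vectors with $\dot s=0$.
\end{proof}

By (i), the flow $\psi$ descends to an action of $\T$ on $Y$. We keep the symbols $\psi$ and $V$ for this action and its generator.

\subsection{The Euler number and the Riemannian volume}

An element $\eta\in\g$ is determined by the three components
\[
\tau(\eta):=\langle\eta e_0,e_1\rangle\in\R, \quad z(\eta):=\Pi\eta e_1+i\,\Pi\eta e_0\in\C^{n-1}, \quad \Phi(\eta):=\Pi\eta\Pi\in\mathfrak{so}(n-1),
\]
where $\Pi$ is the orthogonal projection onto $\R^{n-1}$. The conjugation $\eta\mapsto e^{tE}\eta e^{-tE}$ fixes $\tau$ and $\Phi$ and multiplies $z$ by $e^{-it}$. The pull-back of $\alpha$ to $P$, still denoted by $\alpha$, is $\tau\circ\omega$. A direct computation gives $\tau([\eta_1,\eta_2])=-\sigma(z(\eta_1),z(\eta_2))$. Since $\tau$ vanishes on $\mathfrak{so}(n)$, equation (\ref{structure}) implies
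\begin{equation}\label{dalpha}
d\alpha(X_1,X_2)=\sigma\bigl(z(\omega(X_1)),z(\omega(X_2))\bigr).
\end{equation}
By Proposition \ref{action}, the function $S=\alpha(V)=1+\tau(\xi)$ is constant along the orbits of $\psi$, and
\begin{equation}\label{Sbound}
\frac45<S<\frac65.
\end{equation}

\begin{lem}\label{simple}
The projection $c:\T\rightarrow M$ of every orbit of $\psi$ is injective.
\end{lem}

\begin{proof}
By a shift in time, it is enough to show that $c(t)\neq c(0)$ for $0<t\leq\pi$. Let $x$ be the initial frame and $\xi=\xi(x)$. For $\nu\in[0,1]$, solve (\ref{forced}) with $s=\pi/2$, forcing term $\nu\xi$ and initial condition $x$. For $\nu=1$ the solution projects to $c$, and for $\nu=0$ it projects to a unit speed geodesic $\gamma$. By Lemma \ref{linearised},
\[
\chi'+\nu[\xi,\chi]=\xi+f, \qquad \chi(0)=0, \qquad \|f\|\leq\tfrac{3}{20}\|\chi\|.
\]
The homogeneous equation $\chi'+\nu[\xi,\chi]=0$ preserves the operator norm. So Gronwall's lemma gives
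\[
\|\chi(t)\|\leq\frac t5\,e^{3t/20}\leq\frac t3, \qquad \forall t\in[0,\pi].
\]
Integrating over $\nu$, we get $\mathrm{dist}(c(t),\gamma(t))\leq t/3$. On the other hand, (\ref{inj}) implies
\[
\mathrm{dist}(c(0),\gamma(t))\geq\min\{t,6-t\}>\frac t3, \qquad \forall t\in(0,\pi]. \qedhere
\]
\end{proof}

\begin{prop}\label{volume}
The action $\psi$ on $Y$ is free and has Euler number $2$. Moreover,
\[
\vol(\alpha)=2\,(2\pi)^n\,\frac{\Vol(S^n,g)}{\Vol(S^n,\round)}.
\]
\end{prop}

\begin{proof}
By Lemma \ref{simple}, the action is free and each orbit meets each fibre of $Y\rightarrow M$ at most once. Since $\alpha(V)>0$, Proposition \ref{euler} shows that the Euler number is $2$.

Let $v_k=2\pi^{(k+1)/2}/\Gamma((k+1)/2)$ be the volume of the unit $k$-sphere. The form $\alpha\wedge d\alpha^{n-1}$ induces $(n-1)!$ times the Liouville measure, so
\[
\vol(\alpha)=(n-1)!\,v_{n-1}\,\Vol(S^n,g).
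\]
The duplication formula for $\Gamma$ gives $(n-1)!\,v_{n-1}v_n=2(2\pi)^n$.
\end{proof}

\subsection{Proof of the adaptedness property}

We are now in the setting of part \ref{sec1}. Let us define a model at the point $v=xe_1$ of $Y$, for a given $x\in P$. We set
\[
a=a(x):=z(\xi(x)).
\]
The curves (\ref{chiw}) are constant for two kinds of vectors. We have $\chi_V=E+\xi(x)$, and $\chi_w=\Phi_0$ when $w$ is generated by $\Phi_0\in\mathfrak{so}(n-1)$. In general $(\psi_t^*\alpha)(w)=\tau(\chi_w(t))$. By Proposition \ref{action} (iii), the space $H_v=\ker\theta$ is therefore the isomorphic image of
\[
\tilde H_x:=\{w\in T_xP\mid\tau(\bar\chi_w)=0,\ \Phi(\bar\chi_w)=0\}.
\]
We identify these two spaces and put
\[
z_w(t):=z(\chi_w(t)), \qquad w\in\tilde H_x.
\]
The map $w\mapsto\bar z_w$ is an isomorphism onto $\C^{n-1}$. The identities (\ref{modeleq}) follow from (\ref{dalpha}), because $\sigma$ is invariant under multiplication by $e^{-it}$. So we have a model in the sense of Definition \ref{model}.

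\begin{lem}\label{estimates}
For every $w\in\tilde H_x$,
\[
\|z_w'\|_2\leq\tfrac14\,|\bar z_w|, \qquad |da(w)|\leq\tfrac{13}{25}\,|\bar z_w|.
\]
\end{lem}

\begin{proof}
We may assume that $|\bar z_w|=1$. The curve $\chi=\chi_w$ satisfies (\ref{split}) with $\xi=\xi(x)$, $\dot\xi=d\xi(w)$ and
\[
f=e^{tE}\rho(Ae_0,\eta e_0)e^{-tE}, \qquad \eta=e^{-tE}\chi e^{tE}, \qquad |Ae_0-e_1|\leq\tfrac15.
\]
Set $m:=\|\eta e_0\|_2$. For a curve $h:\T\rightarrow\g$ we use the quantities
\[
\|h\|_{\mathrm{o}}:=\max_{u\in\R^{n+1},\ |u|=1}\|hu\|_2, \qquad \|h\|_*:=\bigl(\|he_0\|_2^2+\|he_1\|_2^2\bigr)^{1/2}.
\]
Both satisfy Wirtinger's inequality on curves with zero mean, and neither increases when the mean is subtracted. Moreover,
\[
\|z(h)\|_2\leq\|h\|_*\leq\sqrt2\,\|h\|_{\mathrm{o}}, \qquad \|[\xi,h]\|_{\mathrm{o}}\leq\tfrac25\,\|h\|_{\mathrm{o}}.
\]

By (\ref{rho}) we have $\|f\|_{\mathrm{o}}\leq\frac18\cdot\frac65\,m=\frac{3}{20}m$. The second equation in (\ref{split}) gives
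\[
\|\zeta\|_{\mathrm{o}}\leq\|\zeta'\|_{\mathrm{o}}\leq\tfrac{3}{20}\,m+\tfrac25\,\|\zeta\|_{\mathrm{o}},
\]
and hence $\|\zeta\|_{\mathrm{o}}\leq m/4$.

The first two columns of $f$ admit a better bound. The quantity $|he_0|^2+|he_1|^2$ is invariant under conjugation by $e^{tE}$, and $\rho(\cdot,\cdot)e_0=0$. Writing $Ae_0=e_1+(Ae_0-e_1)$ and using both inequalities in (\ref{rho}), we find
\begin{equation}\label{fstar}
\|f\|_*=\|\rho(Ae_0,\eta e_0)e_1\|_2\leq\left(\frac{3}{32}+\frac18\cdot\frac15\right)m=\frac{19}{160}\,m.
\end{equation}
Using (\ref{split}) again,
\begin{equation}\label{zstar}
\|\zeta\|_*\leq\|\zeta'\|_*\leq\frac{19}{160}\,m+\sqrt2\cdot\frac25\cdot\frac m4\leq 0.261\,m.
\end{equation}

It remains to bound $m$. With $u(t):=e^{tE}e_0=\cos t\ e_0+\sin t\ e_1$ we have
\[
m=\|\chi u\|_2\leq\|\bar\chi u\|_2+\|\zeta u\|_2\leq\frac{1}{\sqrt2}+\|\zeta\|_*,
\]
because $\tau(\bar\chi)=0$ and $|z(\bar\chi)|=1$. Together with (\ref{zstar}) this gives $m\leq 0.957$, and so
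\[
\|z_w'\|_2\leq\|\zeta'\|_*\leq 0.261\cdot 0.957<\frac14.
\]

Finally, we take the $z$-component of the first equation in (\ref{split}). Since $\tau(\bar\chi)=0$ and $\Phi(\bar\chi)=0$, it reads
\[
da(w)=\bigl(\Phi(\xi)-i\,\tau(\xi)\bigr)\bar z_w-z(\bar f).
\]
Both $\|\Phi(\xi)\|$ and $|\tau(\xi)|$ are less than $1/5$. By (\ref{fstar}),
\[
|da(w)|\leq\frac25+\frac{19}{160}\cdot 0.957<\frac{13}{25}. \qedhere
\]
\end{proof}

\begin{prop}\label{isadapted}
The action $\psi$ is adapted to $\alpha$.
\end{prop}

\begin{proof}
Condition (i) of Definition \ref{adapted} is the first inequality of Lemma \ref{estimates}. To prove (ii), we regard $S$ as a function on $P$ and fix $x\in P$ with $a_0:=a(x)\neq0$. Put $b:=ia_0/|a_0|$ and $L:=13/25$. Let $w$ be the smooth section of $\tilde H$ such that $\bar z_w=b$ at every point, and let $x_r$, $r\in\R$, be its flow line through $x$. By Lemmas \ref{gradient} and \ref{estimates},
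\[
\frac{d}{dr}S(x_r)=-\sigma(a(x_r),b), \qquad |a(x_r)-a_0|\leq L|r|.
\]
Since $\sigma(a_0,b)=|a_0|$, it follows that
\[
\bigl|S(x_r)-S(x)+r|a_0|\bigr|\leq\frac L2\,r^2.
\]
Choosing $r=\pm|a_0|/L$, we obtain
\[
\min S\leq S(x)-\frac{|a_0|^2}{2L}, \qquad \max S\geq S(x)+\frac{|a_0|^2}{2L}.
\]
As $2L=26/25$, this is condition (ii).
\end{proof}

\subsection{Proof of the main theorem}

Set $\ell_-:=2\pi\min S$ and $\ell_+:=2\pi\max S$. By Propositions \ref{volume} and \ref{isadapted}, Theorem \ref{abstract} applies with $N=2$. It shows that $\ell_-$ and $\ell_+$ are lengths of prime closed geodesics and that
\begin{equation}\label{final}
\left(\frac{\ell_-}{2\pi}\right)^n\leq\frac{\Vol(S^n,g)}{\Vol(S^n,\round)}\leq\left(\frac{\ell_+}{2\pi}\right)^n.
\end{equation}
By (\ref{Sbound}) we have $\ell_+<12\pi/5<3\pi/\sqrt{\max K}$, so these geodesics are short. The set of lengths of short closed geodesics is thus non-empty, and it is compact. Hence $\ell_{\max}(g)$ is well defined and
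\[
\ell_{\min}(g)\leq\ell_-\leq\ell_+\leq\ell_{\max}(g).
\]
Together with (\ref{final}), this proves the two inequalities of the theorem.

If one of them is an equality, then so is the corresponding inequality in (\ref{final}). By Theorem \ref{abstract}, the function $S$ is constant and $g$ is Zoll.

Conversely, suppose that $g$ is Zoll and that its prime closed geodesics have length $\ell$. Then $\ell_{\min}(g)=\ell_-=\ell_+=\ell$. By (\ref{inj}) we have $\ell\geq2\pi/\sqrt{\max K}$, so no multiply covered geodesic is short and $\ell_{\max}(g)=\ell$. Now (\ref{final}) shows that both inequalities are equalities. \qed

\appendix

\section{Curvature tensors and periodic primitives}

The first lemma is a form of Berger's estimate for the curvature tensor (see \cite{kar70}). We include the short proof because it matters here that the constant is independent of the dimension.

\begin{lem}\label{karcher}
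Let $\rho$ be an algebraic curvature tensor on a Euclidean space, with sectional curvatures in $[-\epsilon,\epsilon]$. Then
\[
|\rho(u,v)v|\leq\epsilon\,|u||v|^2, \qquad |\rho(u,v)w|\leq\tfrac43\,\epsilon\,|u||v||w|.
\]
\end{lem}

\begin{proof}
The operator $u\mapsto\rho(u,v)v$ is symmetric, and its quadratic form is bounded in absolute value by $\epsilon|u|^2|v|^2$. This gives the first inequality. By the Bianchi identity,
\[
\begin{split}
6\rho(u,v)w&=\rho(u,v+w)(v+w)-\rho(u,v-w)(v-w)\\
&\quad-\rho(v,u+w)(u+w)+\rho(v,u-w)(u-w).
\end{split}
\]
For unit vectors $u,v,w$, the first inequality and the parallelogram law bound the norm of the right-hand side by $8\epsilon$.
\end{proof}

For a bounded measurable function $h$ on $\T$ with values in a finite-dimensional normed space, let $Gh$ be the primitive of $h-\bar h$ with zero mean.

\begin{lem}\label{green}
The operator $G$ satisfies
\begin{equation}\label{green2}
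\|Gh\|_\infty\leq\frac{\pi}{\sqrt3}\,\|h\|_2, \qquad \|G^2h\|_\infty\leq\frac{\pi^2}{\sqrt{45}}\,\|h\|_2.
\end{equation}
Moreover, let $\Lambda$ be a linear operator of norm less than one, and let $\zeta$ be a periodic solution of $\zeta'+\Lambda\zeta=h-\bar h$ with zero mean. Then
\[
\|\zeta\|_\infty\leq\frac\pi2\cdot\frac{\|h\|_\infty}{1-\|\Lambda\|}.
\]
\end{lem}

\begin{proof}
The operator $G^j$ is the convolution, with respect to $dt/2\pi$, with the kernel
\[
k_j(t)=\sum_{l\in\Z\setminus\{0\}}\frac{e^{ilt}}{(il)^j}.
\]
By Parseval's identity $\|k_1\|_2=\pi/\sqrt3$ and $\|k_2\|_2=\pi^2/\sqrt{45}$, which gives (\ref{green2}).

On $(0,2\pi)$ we have $k_1(t)=\pi-t$, so $\|k_1\|_1=\pi/2$. For $j\geq2$ we have $\|k_j\|_1\leq\|k_2\|_2<\pi/2$. Thus every power $G^j$ has norm at most $\pi/2$ on $L^\infty$. Iterating the identity $\zeta=Gh-\Lambda G\zeta$, we obtain
\[
\zeta=\sum_{j\geq0}(-\Lambda)^jG^{j+1}h,
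\]
and the last estimate follows.
\end{proof}

\section{Free circle actions on the unit tangent bundle of a sphere}

The argument below is the one used by Weinstein \cite{wei74} and Yang \cite{yan80} to compute the volume of Zoll spheres. We repeat it because our action is not a geodesic flow. All cohomology groups have integer coefficients.

\begin{prop}\label{euler}
Let $Y$ be the unit tangent bundle of a metric on $S^n$, with Hilbert form $\alpha$. Let $\psi$ be a smooth free action of $\T$ on $Y$ whose generator $V$ satisfies $\alpha(V)>0$. Assume that some fibre $F$ of $Y\rightarrow S^n$ meets each orbit at most once. Then the Euler number of $\psi$ is $2$.
\end{prop}

\begin{proof}
The quotient $B=Y/\T$ is a closed connected orientable manifold of dimension $2n-2$. We use the Gysin sequence
\[
H^{k-1}(Y)\rightarrow H^{k-2}(B)\stackrel{\cup e}{\longrightarrow}H^k(B)\rightarrow H^k(Y)\rightarrow H^{k-1}(B).
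\]

Suppose that $n$ is even. For $0<k<2n-1$ the group $H^k(Y)$ vanishes, except for $H^n(Y)=\Z/2\Z$. By induction, $H^k(B)=0$ for all odd $k$. For even $k$ with $2\leq k\leq2n-2$, multiplication by $e$ is then an injection $H^{k-2}(B)\rightarrow H^k(B)$ with cokernel $H^k(Y)$. Therefore $e^{n-1}$ generates a subgroup of index $2$ in $H^{2n-2}(B)=\Z$.

Suppose that $n$ is odd. Then $H^k(Y)=0$ for $0<k<n-1$, and $H^{n-1}(Y)=\Z$ restricts isomorphically to $H^{n-1}(F)$. The same induction shows that $H^{n-1}(B)$ is free of rank two. It has a basis consisting of $x:=e^{(n-1)/2}$ and of a class $y$ whose pull-back generates $H^{n-1}(Y)$.

Since $V$ is not tangent to $F$ and each orbit meets $F$ at most once, $F$ embeds in $B$. Its normal bundle is isomorphic to $(\ker\alpha)|_F/TF$, and hence to $TF$. Let $\phi\in H^{n-1}(B)$ be the Poincar\'e dual of $F$. In terms of the intersection form of $B$,
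\[
\phi\cdot x=0, \qquad \phi\cdot y=\pm1, \qquad \phi\cdot\phi=\pm2.
\]
The first identity holds because $e$ pulls back to zero on $Y$, and the last one because $F$ is a sphere of even dimension. The intersection form is symmetric and unimodular, so the first two identities force
\[
\phi=\pm\bigl((x\cdot x)\,y-(x\cdot y)\,x\bigr).
\]
Pairing with $\phi$, we conclude that $|\langle e^{n-1},[B]\rangle|=|x\cdot x|=|\phi\cdot\phi|=2$.
\end{proof}

\end{document}
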